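\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\def\pfr{{\mathfrak p}}
\def\qfr{{\mathfrak q}}
\def\Pfr{{\mathfrak P}}
\def\xbf{{\mathbf x}}
\def\ubf{{\mathbf u}}
\def\vbf{{\mathbf v}}
\def\ibf{{\mathbf i}}
\def\jbf{{\mathbf j}}

\begin{document}

\title{Gr\"obner bases of normal projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

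\begin{abstract}
The Castelnuovo-Mumford regularity of a normal projective variety, and hence the degree of its generic reverse lexicographic Gr\"obner basis, is bounded by a fourfold exponential in the cube of its degree. This holds in every dimension and characteristic, and replaces a bound of Ackermann type.
\end{abstract}
\maketitle

\section*{Introduction}

Let $P$ be a homogeneous prime ideal, without linear forms, in a polynomial ring $S$ over an algebraically closed field. Let $e$ and $c$ be the degree and the codimension of the variety $X=\Proj S/P$. How complicated can the equations of $X$ be, if only $e$ is known? By \cite{BS}, the reverse lexicographic Gr\"obner basis of $P$ in generic coordinates has degree at most the Castelnuovo-Mumford regularity $\reg P$. Eisenbud and Goto \cite{EG} conjectured that $\reg P\le e-c+1$. This led Hellus, Hoa and St\"uckrad \cite{HHS} to bound Gr\"obner bases in terms of $e$, and for simplicial toric ideals they came within a factor $2$ of $e-c+1$, even in the natural coordinates.

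Away from toric ideals the situation is much worse. McCullough and Peeva \cite{MP} showed that no polynomial in $e$ bounds $\reg P$, and McCullough \cite{Mc} gave doubly exponential examples. Some bound in terms of $e$ alone does exist. This was deduced in \cite{CCMPV} from the solution of Stillman's conjecture by Ananyan and Hochster \cite{AH}. Its explicit form, due to Caviglia, Liang and Meng \cite{CLM}, is
$$\reg (S/P)\le (e^2)\uparrow^{\,e^4-1}(e+2)$$
in Knuth's arrow notation, which is not primitive recursive. Caviglia and Hilmer \cite{CH} recently obtained towers of fixed height when the generators of $P$ have a bounded number of terms. For smooth varieties in characteristic zero there are polynomial bounds \cite{BEL}. For normal varieties, even projectively normal ones, we know of no dimension-free improvement of the bound of \cite{CLM}. This suggests the following problem.

\smallskip
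{\bf Question}: {\it Is the regularity of a normal projective variety bounded by a tower of exponentials of fixed height in its degree?}
\smallskip

We give a positive answer. Put
$$\beta(e)=2^{2^{e^3}}.$$
We show that for every normal $X$,
$$\pd (S/P)\le\beta(e)\qquad\text{and}\qquad \reg P\le 2^{2^{\beta(e)}}.$$
Only Serre's condition $(S_2)$ on $X$ is used. For an arbitrary $X$ the same bounds hold once the dimension of its non-$(S_2)$ locus is added to $\beta(e)$ (Theorem \ref{B4}). We also obtain an effective purity theorem: each component of the non-normal locus of $S/P$ has codimension at most $\beta(e)$. In particular, a normal variety of dimension at least $\beta(e)$ is projectively normal (Corollary \ref{B6}). We do not expect these bounds to be sharp, and they do not settle the Eisenbud-Goto conjecture for toric ideals.

The method of \cite{AH} places given forms in a subalgebra generated by a regular sequence, so that the polynomial ring is flat over it. The cost of flatness is a deeply nested recursion. In Section \ref{A} we ask only for a factorization through a polynomial ring, which may be neither flat nor injective. This is much cheaper (Lemma \ref{A1}). For torsion-free modules, an argument going back to Auslander \cite{Au} then replaces flatness by the rigidity of Tor (Theorem \ref{A2}). In Section \ref{B} we attach to $S/P$ a matrix of bounded size and degree whose cokernel is torsion-free exactly when $S/P$ satisfies $(S_2)$, and derive the results above.

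\smallskip
{\it Notation}: The field $K$ is algebraically closed, and $p$ is its characteristic exponent, so $p=1$ in characteristic zero. Bold letters denote tuples, and $T=K[\xbf]=K[x_1,\dots,x_N]$ has the standard grading. If $B\subseteq T$ is a $K$-subalgebra and $Q$ is a power of $p$, then $B^{(Q)}=\{f^Q\mid f\in B\}$ is again a $K$-subalgebra. The torsion submodule of a $T$-module $C$ is $\tau(C)$.

\section{Bounds}\label{A}

Say that a $K$-subalgebra $B\subseteq T$ {\it has $b$ parameters} if, for some power $Q$ of $p$, the inclusion $B^{(Q)}\subseteq T$ is a composite of $K$-algebra homomorphisms
$$B^{(Q)}\longrightarrow K[z_1,\dots,z_b]\longrightarrow T.$$
This property passes to subalgebras of $B$ and to larger $b$. If $h\in T$ is transcendental over $B$, then $B[h]$ has $b+1$ parameters, since $h^Q$ can be sent to a new variable.

In the next proof we shift an equation and solve for its forms of top degree. This device is borrowed from Draisma \cite{Dr}; see also \cite{BDES}.

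\begin{Lemma}\label{A1}
An algebra $B\subseteq T$ generated by at most $q$ forms of degree at most $d$, where $d\ge1$, has $(dq)^{2^{d-1}}$ parameters.
\end{Lemma}

\begin{proof}
We use induction on $d$. If $d=1$, then $B$ is a polynomial ring in at most $q$ variables. Let $d\ge2$. Denote the generators of degree $d$ by $h_1,\dots,h_t$, and those of smaller positive degree by $g_1,\dots,g_m$.

\smallskip
{\bf Step 1}: {\it Removing free generators.} We modify the $h_i$ repeatedly, and attach to each a power $q_i$ of $p$, initially $1$. At any stage let
$$B'=K[g_1,\dots,g_m,h_1^{q_1},\dots,h_t^{q_t}]=K[W_1,\dots,W_m,Z_1,\dots,Z_t]/I.$$
The ideal $I$ is homogeneous for $\deg W_j=\deg g_j$ and $\deg Z_i=dq_i$. Fix $\delta$ such that the initial ideal of relations $I$ is generated in degrees at most $\delta$. We want to reach the following situation.

\begin{itemize}
\item[(*)] {\it For no $\kappa$ is $I$ stable under a nonzero derivation $\sum_{q_i=\kappa}c_i\,\partial/\partial Z_i$ with $c_i\in K$.}
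\end{itemize}

Suppose that such a derivation exists. Since $K$ is perfect, an invertible linear change of the $h_i^\kappa$ with $q_i=\kappa$ comes from an invertible linear change of these $h_i$. So we may assume that the derivation is $\partial=\partial/\partial Z_t$. Write a homogeneous generator of $I$ as $F=\sum_{j=0}^kZ_t^jF_j$, with $\partial F_j=0$ and with $k<p$ if $p>1$. Then $k!F_k=\partial^kF\in I$, and by descending induction all $F_j$ lie in $I$. Thus $I$ is generated by homogeneous polynomials of degree at most $\delta$ which are killed by $\partial$.

If none of them involves $Z_t$, then $h_t^{q_t}$ is transcendental over the algebra generated by the other generators of $B'$. We set it aside and decrease $t$. Otherwise $p>1$, they are polynomials in $Z_t^p$ and the other variables, and $dpq_t\le\delta$. We then replace $q_t$ by $pq_t$. In both cases the old polynomial ring is free over the new one, so the same polynomials generate the new ideal of relations. In particular it is still generated in degrees at most $\delta$. The exponents $q_i$ therefore stay bounded, and we reach (*) after finitely many steps.

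Let $a$ be the number of elements set aside, so that now $m+t\le q-a$. These elements are algebraically independent over $B'$. Together with $B'$ they generate an algebra containing $B^{(Q)}$ for some power $Q$ of $p$. Hence, if $B'$ has $b$ parameters, then $B$ has $a+b$ parameters.

\smallskip
{\bf Step 2}: {\it Lowering the degree.} Let $\varphi=(g_1,\dots,g_m,h_1^{q_1},\dots,h_t^{q_t})$, viewed as a map on $K^N$. Fix $\kappa$ and put $J_\kappa=\{i\mid q_i=\kappa\}$. The vectors
\begin{equation}\label{E1}
\Big(\frac{\partial F}{\partial Z_i}(\varphi(\ubf))\Big)_{i\in J_\kappa},\qquad F\in I,\ \ubf\in K^N,
\end{equation}
span $K^{J_\kappa}$. Indeed, if $(c_i)$ is orthogonal to all of them, then $\sum c_i\,\partial F/\partial Z_i$ vanishes on the image of $\varphi$ for every $F\in I$. It then lies in $I$, and $(c_i)=0$ by (*).

For each $\kappa$ choose pairs $(F,\ubf)$ whose vectors (\ref{E1}) form a basis. This requires $t$ pairs in total. Let $\Lambda$ be the algebra generated by the $g_j$ and by the homogeneous components of degrees $1,\dots,d-1$ of all $g_j(\ubf+\xbf)$ and $h_i(\ubf+\xbf)$, for the chosen points $\ubf$. The number of these generators is at most
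$$m+t(m+t)(d-1)\le d(q-a)^2.$$

We claim that $h_i^{q_i}\in\Lambda$ for all $i$. Assume this known whenever $q_i<\kappa$, and let $(F,\ubf)$ be a pair chosen for $\kappa$. Writing $\Lambda_+$ for the part of $\Lambda$ of positive degree, we have
$$g_j(\ubf+\xbf)-g_j(\ubf)\in\Lambda_+,\qquad
h_i(\ubf+\xbf)^{q_i}-h_i(\ubf)^{q_i}\in h_i^{q_i}+\Lambda_+ .$$
Expand $F$ about $\varphi(\ubf)$ and take the component of degree $d\kappa$ of the identity $F(\varphi(\ubf+\xbf))=0$. The forms $h_i^{q_i}$ with $q_i>\kappa$ have too large a degree to contribute. Those with $q_i=\kappa$ contribute only through the linear part of the expansion. All other terms lie in $\Lambda$. Hence
$$\sum_{i\in J_\kappa}\frac{\partial F}{\partial Z_i}(\varphi(\ubf))\,h_i^{\kappa}\in\Lambda .$$
As the coefficient vectors form a basis, $h_i^\kappa\in\Lambda$ for all $i\in J_\kappa$. This proves the claim.

Thus $B'\subseteq\Lambda$. Applying the induction hypothesis to $\Lambda$, we see that $B$ has
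$$a+\big((d-1)d(q-a)^2\big)^{2^{d-2}}\le a+\big(d(q-a)\big)^{2^{d-1}}\le(dq)^{2^{d-1}}$$
parameters.
\end{proof}

The elements set aside in Step 1 may well be algebraic over $\Lambda$. This does no harm, because a factorization has to respect only the relations of $B$. That is why the proof never returns to a degree already treated.

We recall two facts about a Noetherian local ring. The first is the {\it rigidity of Koszul homology}: if $H_1$ vanishes for a sequence in the maximal ideal and a finitely generated module, then so does $H_i$ for all $i\ge1$ (see \cite[Section 1.6]{BH}). The second is the {\it acyclicity lemma} \cite{PS}: a complex $0\to G_b\to\cdots\to G_0$ of finite free modules is acyclic if $b$ is at most the depth of the ring and its homology in positive degrees has finite length.

\begin{Theorem}\label{A2}
Let $\Phi$ be a matrix whose entries lie in a subalgebra $B\subseteq T$ with $b$ parameters, and let $C$ be its cokernel over $T$.
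\begin{itemize}
\item[{\rm (i)}] If $\pfr\in\Spec T$ and $C_\pfr$ is torsion-free, then $\pd C_\pfr\le b$.
\item[{\rm (ii)}] Every minimal prime of the support of $\tau(C)$ has height at most $b$.
\end{itemize}
\end{Theorem}

\begin{proof}
In positive characteristic the Frobenius map of $T$ is flat. Hence raising the entries of $\Phi$ to the power $Q$ changes neither the associated primes of $C$ nor the numbers $\pd C_\pfr$. So we may assume that $B\subseteq T$ itself factors as
$$B\longrightarrow A=K[z_1,\dots,z_b]\stackrel{\psi}{\longrightarrow}T.$$
Let $\Psi$ be the image of $\Phi$ over $A$, and put $D=\coker\Psi$ and $\qfr=\ker\psi$. Then $C=D\otimes_AT$.

Let $\rho$ be the rank of $\Phi$. Its minors of size $\rho+1$ vanish in $B$, so those of $\Psi$ vanish in $A$. Some minor of $\Psi$ of size $\rho$ is not in $\qfr$. Hence $D_\qfr$ is free, and there is a map $\theta:D\to A^r$ which becomes an isomorphism at $\qfr$. Put $U=\ker\theta$ and $E=\coker\theta$. The map $\theta\otimes T:C\to T^r$ is an isomorphism over the fraction field of $T$, so its kernel is $\tau(C)$. Tensoring
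$$0\to U\to D\to\theta(D)\to0,\qquad 0\to\theta(D)\to A^r\to E\to0$$
with $T$, we obtain an exact sequence
\begin{equation}\label{E2}
\Tor_2^A(E,T)\longrightarrow U\otimes_AT\longrightarrow\tau(C)\longrightarrow\Tor_1^A(E,T)\longrightarrow0 .
\end{equation}

Put $w_k=z_k-\psi(z_k)\in A\otimes_KT$. The Koszul complex on $w_1,\dots,w_b$ resolves $T$ by free $A$-modules, whence
$$\Tor_i^A(E,T)=H_i(w_1,\dots,w_b;\,E\otimes_KT).$$
Here $E\otimes_KT$ is finitely generated over $A\otimes_KT$. Localize at the prime $(\pfr,w_1,\dots,w_b)$. Rigidity and (\ref{E2}) give
\begin{equation}\label{E3}
\tau(C)_\pfr=0\quad\Longrightarrow\quad\Tor_i^A(E,T)_\pfr=0\ \text{ for all }i\ge1 .
\end{equation}
Let $G_\bullet$ be a resolution of $E$ by finite projective $A$-modules, of length at most $b$.

(i) By (\ref{E3}), $G_\bullet\otimes_AT_\pfr$ is a free resolution of $E\otimes_AT_\pfr$. The assertion follows from the exact sequence $0\to C_\pfr\to T_\pfr^r\to E\otimes_AT_\pfr\to0$.

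(ii) Suppose that $\pfr$ is such a minimal prime and $\hgt\pfr>b$. By (\ref{E3}), applied to the primes strictly contained in $\pfr$, the homology of $G_\bullet\otimes_AT_\pfr$ in positive degrees has finite length. It vanishes by the acyclicity lemma. Now (\ref{E2}) gives $(U\otimes_AT)_\pfr\cong\tau(C)_\pfr$, so $\pfr$ is minimal in the support of $U\otimes_AT$. That support is cut out by the $b$ equations $w_k=0$ in $\operatorname{Supp}(U)\times\mathbb A^N$, whose components have dimension at least $N$. By Krull's theorem $\dim T/\pfr\ge N-b$, a contradiction.
\end{proof}

\section{Normal varieties}\label{B}

In this section $R=S/P$ is as in the introduction, with $e\ge2$ and $N=\dim R$. Recall that $c\le e-1$. After a general linear change of coordinates we have $S=T[y_1,\dots,y_c]$, the ring $R$ is finite over $T$, and the extension $L/L_0$ of the fraction fields of $R$ and $T$ is separable of degree $e$. The minimal polynomial $F_j$ of $y_j$ over $L_0$ is a form in $T[y_j]$ of degree at most $e$. Hence the monomials
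$$y_1^{a_1}\cdots y_c^{a_c},\qquad 0\le a_j<e,$$
generate $R$ over $T$. Call them $m_1,\dots,m_\mu$. We have $\mu\le e^{e-1}$ and $\deg m_i\le(e-1)^2$.

Let $\Sigma\subset\Spec R$ be the locus where $(S_2)$ fails. It is the union of the sets $V(\Pfr)$ for the finitely many primes $\Pfr$ with $\hgt\Pfr\ge2$ and $\depth R_\Pfr=1$, and these primes are homogeneous. Let $\pi:\Spec R\to\Spec T$ be the projection.

We have no control of the relations among the $m_i$. We therefore describe $R$ as the image of a matrix.

\begin{Lemma}\label{B1}
There is an exact sequence of $T$-modules $0\to R\to T^\nu\to C\to0$ with the following properties.
\begin{itemize}
\item[{\rm (i)}] $C$ is the cokernel of a matrix with at most $e^{e(e-1)}$ entries, each of which is a form of degree at most $e(e-1)^2$.
\item[{\rm (ii)}] The support of $\tau(C)$ is $\pi(\Sigma)$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $\Delta:L^e\to L_0$ be the determinant with respect to a basis of $L$ chosen among the $m_i$. Its values on tuples of the $m_i$ are quotients of forms. Since $T$ is factorial, we can rescale $\Delta$ so that the elements
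$$\Delta_\ibf=\Delta(m_{i_1},\dots,m_{i_e}),\qquad \ibf\in\{1,\dots,\mu\}^e,$$
are forms in $T$ without a common factor. Define
$$\iota:R\to T^\nu,\qquad w\mapsto\big(\Delta(m_{j_1},\dots,m_{j_{e-1}},w)\big)_{\jbf},$$
where $\jbf$ runs through the $\nu=\mu^{e-1}$ tuples of length $e-1$. This map is injective, because the $m_i$ span $L$. Its cokernel $C$ is presented by the $\nu\times\mu$ matrix with entries $\Delta_\ibf$.

(i) There are $\mu^e\le e^{e(e-1)}$ entries. By separability there is a nonzero $\gamma\in L_0$ such that
$$\det\big(\Tr(m_{i_k}m_{i_l})\big)_{k,l}=\gamma\,\Delta_\ibf^2\qquad\text{for all }\ibf .$$
The left side is a form in $T$ of degree $2\sum_k\deg m_{i_k}$. As the $\Delta_\ibf$ have no common factor, $\gamma\in T$. So every nonzero $\Delta_\ibf$ has degree at most $\sum_k\deg m_{i_k}\le e(e-1)^2$.

(ii) If $\hgt\pfr=1$, then some $\Delta_\ibf$ is not in $\pfr$. By Cramer's rule $m_{i_1},\dots,m_{i_e}$ is a basis of $R_\pfr$. The $e$ coordinates of $\iota$ obtained by omitting one entry of $\ibf$ define an isomorphism $R_\pfr\to T_\pfr^e$. Thus $\iota$ splits at $\pfr$, and $C_\pfr$ is free.

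If $\hgt\pfr\ge2$, then $H^0_\pfr(C_\pfr)\cong H^1_\pfr(R_\pfr)$. So $\pfr$ is associated to $C$ if and only if the $T_\pfr$-module $R_\pfr$ has depth $1$. This depth is the minimum of $\depth R_\Pfr$ over the primes $\Pfr$ above $\pfr$, all of which have the same height as $\pfr$. Hence the nonzero associated primes of $C$ are exactly the images of the primes defining $\Sigma$.
\end{proof}

From now on put
$$d=e(e-1)^2,\qquad q=e^{e(e-1)},\qquad b=(dq)^{2^{d-1}}.$$
Since $\log_2(dq)\le e(e^2-e+3)\le2^{3e}$ and $d-1+3e\le e^3-1$, we have $b\le\sqrt{\beta(e)}$. In particular
\begin{equation}\label{E4}
b+2e\le\beta(e).
\end{equation}

\begin{Theorem}\label{B2}
Every irreducible component of $\Sigma$ has codimension at most $b$ in $\Spec R$. If $\Sigma$ is empty, then $\dim R-\depth R\le b$.
\end{Theorem}

\begin{proof}
By Lemmas \ref{A1} and \ref{B1}, Theorem \ref{A2} applies to $C$ with this value of $b$. If $\Sigma$ is empty, then $C$ is torsion-free. At the homogeneous maximal ideal of $T$ we get $\pd C\le b$, and therefore $\pd_TR\le b$. The Auslander-Buchsbaum formula gives the second assertion.

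By Theorem \ref{A2}(ii), the components of $\pi(\Sigma)$ have codimension at most $b$. Since $\pi$ is finite, it remains to check that $\pi(\Sigma_1)\not\subseteq\pi(\Sigma_2)$ for distinct components $\Sigma_1,\Sigma_2$ of $\Sigma$. Before choosing the coordinates, fix a point $\vbf\in\Sigma_1\setminus\Sigma_2$ in $K^{N+c}$. The closed cone over $\Sigma_2-\vbf$ has dimension at most $N-1$. The kernel of $\pi$ is a general subspace of dimension $c$, so it meets this cone only at the origin. Hence $\pi(\vbf)\notin\pi(\Sigma_2)$.
\end{proof}

To pass to the regularity we need a bound in a fixed number of variables. The following one is known. It rests on a lemma of Chardin, which is used in the same way in \cite{CH}. We include the argument, and recall from \cite{CS} that an ideal generated by forms of degree at most $\delta$ in $n\ge2$ variables has regularity at most $(2\delta)^{2^{n-2}}$.

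\begin{Lemma}\label{B3}
If $S$ has $n$ variables, then $\reg P\le(2e^2)^{2^{n-2}}$.
\end{Lemma}

\begin{proof}
Let $J=(F_1,\dots,F_c)$ and $\sigma=\sum_j(\deg F_j-1)$, so that $1\le\sigma\le e^2$. The complete intersection $S/J$ has regularity $\sigma$, and $\operatorname{Hom}_T(S/J,T)\cong(S/J)(\sigma)$. The composite of $S/J\to R$ with $\Tr:R\to T$ is an element of degree $0$ of this module. Its annihilator is $P$, because the trace form is nondegenerate. Hence $P=J:g$ for a form $g$ of degree $\sigma$. The exact sequence
$$0\to R(-\sigma)\to S/J\to S/(J,g)\to0$$
gives $\reg P\le\reg R+\sigma\le\max\{\sigma,\ \reg(J,g)\}$. The ideal $(J,g)$ is generated in degrees at most $e^2$, so the bound of \cite{CS} completes the proof.
\end{proof}

We can now prove the main result.

\begin{Theorem}\label{B4}
Let $P\subset S$ be a homogeneous prime ideal of degree $e\ge2$ without linear forms. Let $s$ be the dimension of the locus in $X=\Proj S/P$ where $(S_2)$ fails, with $s=-1$ if it is empty. Then
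$$\pd(S/P)\le\beta(e)+s\qquad\text{and}\qquad\reg P\le2^{2^{\beta(e)+s}}.$$
\end{Theorem}

\begin{proof}
We first find a prime ideal with the same degree and graded Betti numbers as $P$, in at most $b+s+e+2$ variables.

\smallskip
{\bf Case 1}: $\Sigma\ne\emptyset$. Then $\dim\Sigma=s+1$, so $N\le b+s+1$ by Theorem \ref{B2}. As $c\le e-1$, we can take $P$ itself.

\smallskip
{\bf Case 2}: $\Sigma=\emptyset$. Then $s=-1$ and $\depth R\ge2$. If $\depth R\ge3$, let $\ell$ be a general linear form. By Bertini's theorem $\Proj R/\ell R$ is integral, and $R/\ell R$ has positive depth. So $R/\ell R$ is a domain, with the same degree and graded Betti numbers as $R$. Repeating this, we reach a domain of depth $2$. Its dimension is $N-\depth R+2\le b+2$ by Theorem \ref{B2}, so it has at most $b+e+1$ variables.

\smallskip
Let $n\le b+s+e+2$ be the number of variables obtained. By (\ref{E4}), $\pd(S/P)\le n\le\beta(e)+s$. Since $2e^2\le2^{2^e}$, Lemma \ref{B3} gives $\reg P\le2^{2^{n-2+e}}$. Finally $n-2+e\le b+2e+s\le\beta(e)+s$.
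\end{proof}

Normal varieties satisfy $(S_2)$. Together with \cite{BS}, this answers the question of the introduction.

\begin{Corollary}\label{B5}
Assume that $X$ is normal. Then $\reg P\le2^{2^{\beta(e)}}$. In particular, $P$ is generated in degrees at most $2^{2^{\beta(e)}}$, and its reduced reverse lexicographic Gr\"obner basis in generic coordinates satisfies the same bound.
\end{Corollary}

\begin{Corollary}\label{B6}
For any $X$, each irreducible component of the non-normal locus of $\Spec R$ has codimension at most $\beta(e)$. A normal projective variety of degree $e$ and dimension at least $\beta(e)$ is projectively normal.
\end{Corollary}

\begin{proof}
By Serre's criterion, a component of the non-normal locus either has codimension $1$ or is a component of $\Sigma$. So the first assertion follows from Theorem \ref{B2}. If $X$ is normal, the non-normal locus is contained in the vertex, which has codimension $\dim X+1$. When $\dim X\ge\beta(e)$, it must be empty.
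\end{proof}

The threshold on the dimension has to grow with $e$, even for smooth toric varieties.

\begin{Example}\label{B7}
Let $e\ge4$ and $m=e-4$. With $\deg u_i=1$ and $\deg t=0$, put
$$R=K[u_0,\ u_0t,\ u_0t^3,\ u_0t^4,\ u_1,\ u_1t,\ \dots,\ u_m,\ u_mt].$$
Adjoining $u_0t^2$ gives the coordinate ring of the smooth rational normal scroll of type $(4,1,\dots,1)$. The square of $u_0t^2$, and its product with each generator of $R$, lie in $R$. So $\Proj R$ is isomorphic to the scroll. It has degree $e$ and dimension $e-3$, but $R$ is not normal. We do not know whether $\beta(e)$ can be replaced by a polynomial in Corollary \ref{B6}.
\end{Example}

\begin{thebibliography}{99}

\bibitem{AH} T. Ananyan and M. Hochster, Small subalgebras of polynomial rings and Stillman's conjecture, J. Amer. Math. Soc. 33 (2020), 291--309.

\bibitem{Au} M. Auslander, Modules over unramified regular local rings, Illinois J. Math. 5 (1961), 631--647.

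\bibitem{BS} D. Bayer and M. Stillman, A criterion for detecting $m$-regularity, Invent. Math. 87 (1987), 1--11.

\bibitem{BEL} A. Bertram, L. Ein and R. Lazarsfeld, Vanishing theorems, a theorem of Severi, and the equations defining projective varieties, J. Amer. Math. Soc. 4 (1991), 587--602.

\bibitem{BDES} A. Bik, J. Draisma, R. H. Eggermont and A. Snowden, The geometry of polynomial representations, Int. Math. Res. Not. (2023), 14131--14195.

\bibitem{BH} W. Bruns and J. Herzog, Cohen-Macaulay rings, revised edition, Cambridge University Press, 1998.

\bibitem{CCMPV} G. Caviglia, M. Chardin, J. McCullough, I. Peeva and M. Varbaro, Regularity of prime ideals, Math. Z. 291 (2019), 421--435.

\bibitem{CH} G. Caviglia and K. Hilmer, Bounds for regularity of toric varieties in terms of multiplicity, arXiv:2610.03368.

\bibitem{CLM} G. Caviglia, Y. Liang and C. Meng, Explicit Stillman bounds for all degrees, arXiv:2507.19617.

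\bibitem{CS} G. Caviglia and E. Sbarra, Characteristic-free bounds for the Castelnuovo-Mumford regularity, Compos. Math. 141 (2005), 1365--1373.

\bibitem{Dr} J. Draisma, Topological Noetherianity of polynomial functors, J. Amer. Math. Soc. 32 (2019), 691--707.

\bibitem{EG} D. Eisenbud and S. Goto, Linear free resolutions and minimal multiplicity, J. Algebra 88 (1984), 89--133.

\bibitem{HHS} M. Hellus, L. T. Hoa and J. St\"uckrad, Gr\"obner bases of simplicial toric ideals, arXiv:0710.5347.

\bibitem{Mc} J. McCullough, Prime ideals and three-generated ideals with large regularity, C. R. Math. 362 (2024), 251--255.

\bibitem{MP} J. McCullough and I. Peeva, Counterexamples to the Eisenbud-Goto regularity conjecture, J. Amer. Math. Soc. 31 (2018), 473--496.

\bibitem{PS} C. Peskine and L. Szpiro, Dimension projective finie et cohomologie locale, Publ. Math. IH\'ES 42 (1973), 47--119.

\end{thebibliography}

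\end{document}
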